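\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\epsilon}

\title[Analytic random diffeomorphisms]{Analytic Random Diffeomorphisms of Surfaces: A Nonlinear Furstenberg Theorem}
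\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a tuple of real analytic area preserving diffeomorphisms of a closed surface that generates a group containing a non-abelian free subgroup. We prove that its random compositions have a positive Lyapunov exponent at almost every point, unless the group consists of isometries of a round sphere or projective plane.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The main result}
Furstenberg's theorem \cite{F} gives an algebraic criterion for the growth of random products in $\SL(2,\R)$: the Lyapunov exponent is positive whenever the matrices generate a group containing a non-abelian free subgroup. This paper shows that the same criterion governs nonlinear analytic maps, with one exception.

Let $M$ be a closed connected real analytic surface with an analytic area $\vol$ of total mass one. Let $(f_1,\ldots,f_m)$ be area preserving analytic diffeomorphisms of $M$. Choose $\omega_1,\omega_2,\ldots$ independently and uniformly from $\{1,\ldots,m\}$, and put $f^n_\omega=f_{\omega_n}\cdots f_{\omega_1}$. For almost every $x$ the limit
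\[
\lambda(x)=\lim_{n\to\infty}\frac1n\ln\|D_xf^n_\omega\|
\]
exists almost surely and does not depend on $\omega$.

\begin{thm}[Nonlinear Furstenberg Theorem]\label{thm:main}
Suppose that the group $\Gamma$ generated by $f_1,\ldots,f_m$ contains a non-abelian free subgroup. Then exactly one of the following holds.
\begin{enumerate}
\item $\lambda(x)>0$ for almost every $x\in M$.
\item $M$ is the sphere or the projective plane, and $\Gamma$ preserves an analytic metric of constant positive curvature.
\end{enumerate}
\end{thm}

The tuple is not assumed to be generic, ergodic, or close to a model system. We deduce the theorem from a rigidity statement in which no randomness appears. An \emph{invariant projective family} for a countable group $\Gamma$ consists of an invariant set $A\subseteq M$ of positive area and a measurable family of probability measures $m_x$ on $\mathbb{P}T_xM$, $x\in A$, such that $(D_xg)_*m_x=m_{gx}$ almost everywhere for all $g\in\Gamma$. Measurable invariant metrics and line fields are examples.

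\begin{thm}\label{thm:rigidity}
Let $\Gamma$ be a countable group of area preserving analytic diffeomorphisms of $M$ containing a non-abelian free subgroup. If $\Gamma$ has an invariant projective family, then it preserves an analytic metric of constant positive curvature on $M$.
\end{thm}

The theory of expanding on average systems starts from the hypothesis that, for some $n$,
\begin{equation}\label{eq:EoA}
\mathbb{E}\left[\ln\|D_xf^n_\omega v\|\right]>0\quad\text{for all unit vectors }v\in T_xM
\end{equation}
at every point $x$. Our results show that \eqref{eq:EoA} is automatic at almost every point, with $n$ depending on the point.

\begin{cor}\label{cor:main}
In case (1) of Theorem \ref{thm:main} the following hold.
\begin{enumerate}[label=(\alph*)]
\item For almost every $x$, the law of the stable direction at $x$ has no atoms, and
\[
\lim_{n\to\infty}\ \inf_{\|v\|=1}\frac1n\,\mathbb{E}\left[\ln\|D_xf^n_\omega v\|\right]=\lambda(x)>0.
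\]
\item Up to a null set, $M$ is a countable union of ergodic components of positive area.
\end{enumerate}
\end{cor}

\begin{rem}
We do not obtain \eqref{eq:EoA} at every point, nor ergodicity. The hypothesis does not exclude a common fixed point with trivial derivative, or a common invariant curve. Analyticity is essential. Appendix \ref{app} gives a $C^\infty$ area preserving action of a free group, on any closed surface, that is free and has zero exponent on a set of positive area.
\end{rem}

\subsection{Examples}
A group contains a non-abelian free subgroup as soon as one of its quotients does. So the hypothesis can be checked on homology, on mapping classes, or on derivatives at a common fixed point.

\begin{example}
Let $A_1,\ldots,A_m$ generate a non-elementary subgroup of $\SL(2,\Z)$, and let $f_i$ be any area preserving analytic diffeomorphism of $\T^2$ homotopic to $A_i$. Then $\lambda>0$ almost everywhere. For $f_i$ close to $A_i$ this follows from the openness of \eqref{eq:EoA}, see \cite{DD1}. Here the perturbation may be arbitrarily large. Likewise, on any surface, mapping classes that generate a non-abelian free group force $\lambda>0$ almost everywhere.
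\end{example}

\begin{example}
Let $f_k(x,y)=(x+y+k\sin x,\,y+k\sin x)$ be the standard map, and let $k\ne k'$. At the origin, the derivative of $f_{k'}^{-1}f_k$ is a nontrivial unipotent whose eigenline is moved by $Df_k$. Hence $\langle f_k,f_{k'}\rangle$ contains a free subgroup. So random compositions of any two distinct standard maps have $\lambda>0$ almost everywhere, however small the parameters and their difference are.
\end{example}

\begin{example}
Let $R_1,R_2$ generate a dense subgroup of $\SO(3)$, and let $f$ be an area preserving analytic diffeomorphism of $S^2$. By the Tits alternative, the theorem applies to $(R_1,R_2,f)$. The second alternative occurs exactly when $f$ is an isometry.
\end{example}

\subsection{Relationship with other works}
Much is known once \eqref{eq:EoA} is assumed at every point. Brown and Rodriguez Hertz \cite{BRH} and Chung \cite{Ch} classify stationary measures on surfaces. DeWitt and Dolgopyat \cite{DD1} prove exponential mixing, and their paper was the starting point for this one. Higher dimensional results appear in \cite{DD2,DDZ,BZ}. These works leave open the question of which tuples are hyperbolic in the first place.

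Ledrappier's invariance principle \cite{Le} shows that a zero exponent produces an invariant projective family. That family is only measurable, so it is hard to exclude for a given tuple. It can be destroyed by perturbation, as in Barrientos--Malicet \cite{BM}; see also Obata--Poletti \cite{OP}. Positive exponents for standard maps are obtained in \cite{BXY,Ch} when the coupling is large and the noise is rich enough.

Two earlier results are closest to Theorem \ref{thm:main}. Dolgopyat and Krikorian \cite{DK} prove the same dichotomy for $C^\infty$ tuples that are close to a tuple of rotations generating a dense group. Theorem \ref{thm:main} is a global version of their theorem for analytic maps of surfaces. Cantat and Dujardin \cite{CD} prove hyperbolicity for non-elementary automorphism groups of projective surfaces that contain parabolic elements, using the fibrations that those elements preserve.

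Our method comes from the theory of non-discrete groups of diffeomorphisms. The convergence of iterated commutators is due to Ghys \cite{Gh}, after Zassenhaus. Pigeonhole arguments that find elements near the identity when derivatives grow slowly appear in \cite{DKN,HKR}. In dimension one, Nakai \cite{Na} and Rebelo \cite{Re} obtain flows in the closure of a group by renormalizing at a fixed point, and we use their device in \S\ref{ss:line}. For germs in higher dimension, see \cite{RR,Ri}. The passage between scales in Section \ref{sec:persist} is in the spirit of the Solovay--Kitaev theorem \cite{Ki}. In our setting there is neither a fixed point to start from nor an ambient Lie group. Sections \ref{sec:persist} and \ref{sec:exist} supply the substitutes.

\section{Setting and basic definitions}

\subsection{Conventions}
From now on $M$ is oriented. To prove Theorem \ref{thm:rigidity} for a non-orientable surface, apply it to the group of all lifts of $\Gamma$ to the orientation cover. We write $\Gamma^+$ for the orientation preserving subgroup. A \emph{free pair} is a pair in $\Gamma^+$ that freely generates a free group. Two non-commuting elements of a free group form such a pair.

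We use analytic charts in which the area form is constant. The ball $B(x,r)$ is a ball in $\C^2$, its real part is $B_\R(x,r)$, and $B_r=B(0,r)$. If $g$ extends holomorphically to $B(x,r)$, its \emph{size} there is $\|g\|_{x,r}=\sup|g(z)-z|$. We abbreviate $\|g\|_r=\|g\|_{0,r}$. The time one map of a vector field $X$ is $\exp X$. The derived series of a group or Lie algebra is denoted $G^{(j)}$, and the lower central series of a Lie algebra is denoted $\fL_k$. We write $Y\wedge Y'$ for the determinant of two vector fields, and we often use the following fact:
\begin{equation}\label{eq:wedge}
\text{if $Y,Y'$ are divergence free, then $[Y,Y']$ is the Hamiltonian field of $\pm Y\wedge Y'$.}
\end{equation}

\subsection{Facts from complex analysis}
The following four facts are standard.

\begin{enumerate}[label=(A\arabic*),leftmargin=*]
\item\label{A1} (Commutators.) If $\|a\|_r,\|b\|_r\le\eps$ and $10\eps\le d<r$, then $\|[a,b]\|_{r-d}\le C\eps^2/d$. This follows from Cauchy's estimates; see \cite{Gh}.

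\item\label{A2} (Propagation of smallness \cite{Br}.) Let $\Omega$ be a ball with real center, or a connected neighborhood of $M$ in a complexification. Let $Q\subset\Omega$ be compact. If $u$ is holomorphic on $\Omega$, $|u|\le1$, and $E\subseteq Q$ is a real set of area at least $\alpha\in(0,1/2]$, then
\[
\sup_Q|u|\le 2\Big(\sup_E|u|\Big)^{c/\ln(1/\alpha)},\qquad c=c(Q,\Omega)>0.
\]

\item\label{A3} (Two constants theorem.) If $|u|\le1$ on $B_\R(0,2)$ and $|u|\le e^{N}$ on $B_2$, then $|u(z)|\le e^{CN|\operatorname{Im}z|}$ on $B_1$.

\item\label{A4} (Logarithms \cite{Ne,BG,GV1,GV2}.) If $\|g\|_{x,r}\le\eps r$ and $\eps$ is small, then there is a holomorphic vector field $X$ on $B(x,r/2)$ such that
\[
|X-(g-\id)|\le C\eps^2r\ \text{ on }B(x,r/2),\qquad |\exp X-g|\le re^{-c/\eps}\ \text{ on }B(x,r/4).
\]
It can be taken real if $g$ is real, and divergence free if $g$ preserves the area form. We write $X=\log g$. The same holds in one variable.
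\end{enumerate}

\subsection{Moderate and negligible sequences}\label{ss:gauge}
Several proofs argue by contradiction along a sequence indexed by $n$, with a parameter $N=N_n\to\infty$. We fix a non-principal ultrafilter, understand every statement to hold on a set of $n$ in the ultrafilter, and omit $n$ from the notation. The constants $C$ and $K$ do not depend on $n$.

A sequence is \emph{moderate} if it is bounded by $e^{CN}$ for some $C$, and \emph{negligible} if it is bounded by $e^{-KN}$ for every $K$. For functions on an open set, these bounds are required on each compact subset. The symbol $\equiv$ denotes equality up to a negligible error. In \S\ref{ss:global} only, we use the \emph{coarse gauge}, in which the two bounds are replaced by $\exp(N^C)$ and $\exp(-N^K)$.

Moderate real sequences modulo negligible ones form Robinson's field $\K$. It carries the non-archimedean absolute value $|c|_\K=\lim|c_n|^{1/N}$. Nonzero integers have absolute value one. The field is spherically complete \cite{Lu}, so the Hahn--Banach theorem holds over it \cite{In}.

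A vector field or a map is \emph{tame} if its size is at most $N^{-K}$ for every $K$. By \ref{A4}, a tame map satisfies $g\equiv\exp\log g$.

\begin{lem}\label{lem:interp}
In either gauge, let $X,X'$ be tame holomorphic vector fields and let $Y$ be a moderate one.
\begin{enumerate}
\item If $\exp X\equiv\exp X'$, then $X\equiv X'$.
\item If $(\exp X)_*Y\equiv Y$, then $[X,Y]\equiv0$.
\item If $[\exp X,\exp X']\equiv\id$, then $[X,X']\equiv0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F(t)$ be $\exp tX-\exp tX'$ in (1), and $(\exp tX)_*Y-Y$ in (2). Fix $K$. Put $J=\lceil KN\rceil$, or $J=\lceil N^K\rceil$ in the coarse gauge. On $|t|\le100J$ the function $F$ is holomorphic and has a moderate bound independent of $K$. It is uniformly negligible at $t=0,1,\ldots,J$. Lagrange interpolation gives
\[
\sup_{|t|\le1}|F(t)|\le C^J\max_{0\le j\le J}|F(j)|+2^{-J}\sup|F|.
\]
As $K$ is arbitrary, $F'(0)\equiv0$. This proves (1) and (2). In (3), part (1) gives $(\exp X)_*X'\equiv X'$, and then (2) applies.
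\end{proof}

\section{Outline of the paper}

The proof of Theorem \ref{thm:rigidity} has four steps. The first says that an invariant projective family forces the group to be locally non-discrete.

\begin{prop}\label{prop:pair}
Under the hypotheses of Theorem \ref{thm:rigidity}, there is a chart in which $A\cap B_\R(0,1)$ has positive area, and there is a free pair $(a_0,b_0)$, such that the free pairs defined by
\begin{equation}\label{eq:ghys}
a_{k+1}=[a_k,b_k],\qquad b_{k+1}=[a_k,a_{k+1}]
\end{equation}
satisfy $\|a_k\|_9,\|b_k\|_9\to0$.
\end{prop}

We work in this chart for the rest of the paper. Non-discreteness alone gives no regularity. The sizes of the $a_k$ could be very lacunary, and these maps could oscillate at ever higher frequencies. What we need is a supply of approximate translations at \emph{every} scale. Fix $\theta=10^{-3}$, and let $e_1,e_2$ be the standard basis.

\begin{defn}\label{def:hom}
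A \emph{frame of size $\delta$} at a real point $x$ is a pair $g_1,g_2\in\Gamma^+$ that extends holomorphically to $B(x,\delta^\theta)$ and satisfies $|g_i(z)-z-\delta e_i|\le\delta/100$ there. The point $x$ is \emph{homogeneous} if it has frames of all sufficiently small sizes.
\end{defn}

\begin{prop}\label{prop:exist}
Suppose that a sequence of free pairs as in \eqref{eq:ghys} tends to the identity on $B_9$. Then every set $E\subseteq B_\R(0,1)$ of positive area contains a homogeneous point.
\end{prop}

This second step is the main one. In Section \ref{sec:persist} we show that if the group looks non-solvable at one sufficiently small scale, then it does so at all smaller scales, and frames exist. The reason is a Noetherian property of Lie algebras of vector fields over $\K$. In Section \ref{sec:exist} we suppose that the group looks solvable at every scale. Iterated commutators then decay like a tower of exponentials. This is so fast that their smallness spreads from the chart to all of $M$. On the closed surface, KAM theory produces invariant circles, and these force a relation in the free group.

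The third step, in Section \ref{sec:reg}, shows that every measurable invariant structure is $C^4$ near a homogeneous point. The fourth, in Section \ref{sec:final}, uses the finiteness of the area to exclude every smooth invariant structure other than the round metric.

\section{Elements close to the identity}

\begin{proof}[Proof of Proposition \ref{prop:pair}]
Take a free pair $f,g$ and consider the simple random walk $w_n$ with steps $f^{\pm1},g^{\pm1}$.

\noindent\textbf{Step 1.} (The exponent of this walk vanishes on $A$.) The measure $\hat m=\int_Am_x\,d\vol$ on $\mathbb{P}TM$ is invariant. On any invariant subset of $\mathbb{P}TM$, the integrals of $\ln\|Df\,v\|$ and $\ln\|Df^{-1}v\|$ are opposite, and the same holds for $g$. By the random ergodic theorem, $n^{-1}\ln\|Dw_nv\|\to0$ almost surely for $\hat m$-almost every $v$. By Oseledets' theorem this limit is plus or minus the top exponent. So the exponent is zero on $A$.

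\noindent\textbf{Step 2.} (Counting.) Fix a density point $x$ of $A$ at which the exponent is zero, and let $\beta=10^{-3}$. Use a finite atlas in which the generators extend holomorphically. For large $n$, with probability at least $1/2$, the matrices $P_j=D_xw_j$ satisfy $\|P_j^{\pm1}\|\le e^{\beta n}$ for all $j\le n$. Put $r=e^{-5\beta n}$. For complex $|z|\le r$ let $z_j=w_j(x+z)-w_j(x)$. Then
\[
P_{j+1}^{-1}z_{j+1}=P_j^{-1}z_j+O(e^{\beta n}|z_j|^2).
\]
By induction $|z_j|\le2e^{\beta n}r$, so $w_n$ extends to $B(x,r)$, and
\[
w_n(x+z)=w_n(x)+P_n\big(z+O(ne^{-2\beta n}r)\big).
\]

Sort these words by the value of $(w_n(x),P_n)$ to within $e^{-10\beta n}$. There are $O(e^{64\beta n})$ classes. If $w,w'$ are in the same class, then $\|w^{-1}w'\|_{x,r/2}=o(r)$. By Kesten's theorem \cite{Ke}, each group element has probability at most $(\sqrt3/2)^n$. So some class contains exponentially many distinct elements. Hence exponentially many elements of length at most $2n$ have size $o(r)$ on $B(x,r/2)$. A set of pairwise commuting elements of a free group lies in a cyclic subgroup, and such a subgroup has at most $4n+1$ elements of length at most $2n$. Therefore two of our elements, $a_0$ and $b_0$, do not commute.

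\noindent\textbf{Step 3.} Rescale $B(x,r/2)$ to $B_{10}$, with $n$ so large that $\|a_0\|_{10}$ and $\|b_0\|_{10}$ are very small. The pairs \eqref{eq:ghys} are free. Apply \ref{A1}, giving up radius $2^{-k-1}$ at step $k$. The sizes satisfy $\eps_{k+1}\le C2^k\eps_k^2$, so they tend to zero on $B_9$.
\end{proof}

\section{Persistence of non-solvability}\label{sec:persist}

Let $P(Z_1,\ldots,Z_{16})$ be the balanced iterated bracket of depth four. Its values span the fourth derived algebra. For $Z=(Z_1,\ldots,Z_{32})$ put
\[
\Delta(Z)=P(Z_1,\ldots,Z_{16})\wedge P(Z_{17},\ldots,Z_{32}).
\]

\begin{defn}
A \emph{$\kappa$-system} at a real point $x$ consists of a radius $r\in[\kappa,1]$ and real, holomorphic, divergence free vector fields $Z_1,\ldots,Z_{32}$ on $B(x,r)$ with $|Z_i|\le r$ and $|\Delta(Z)(x)|\ge\kappa$. We say that $x$ has property $\mathcal{P}(\kappa,\delta)$ if there are a $\kappa$-system and elements $g_i\in\Gamma^+$ such that
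\[
|g_i-\exp(\delta Z_i)|\le e^{-1/\sqrt\delta}\quad\text{on }B(x,r/2).
\]
\end{defn}

\begin{prop}\label{prop:persist}
For every $p>0$ there is $\kappa_0>0$ such that if $x$ has property $\mathcal{P}(\kappa,\delta)$ with $\kappa\le\kappa_0$ and $\delta\le\kappa^p$, then $x$ is homogeneous.
\end{prop}

Longer commutators give smaller elements, but they may also become more and more degenerate. We show first that this degeneration stops.

\subsection{The lower central series stabilizes}
Let $\mathcal{T}$ be the space of vector fields $\sum c_{\alpha,i}w^\alpha\partial_i$ over $\K$ with $|c_{\alpha,i}|_\K\to0$. For $0<\rho\le1$ give it the Gauss norm $\|\cdot\|_\rho=\max|c_{\alpha,i}|_\K\,\rho^{|\alpha|}$. Note that $\|[Y,Y']\|_1\le\|Y\|_1\|Y'\|_1$.

\begin{lem}\label{lem:noether}
Let $\fL\subseteq\mathcal{T}$ be a Lie algebra over $\K$ containing fields $\partial_i+R_i$, $i=1,2$, with $\|R_i\|_1<1$. Then there is $k_0$ such that for all $k\ge k_0$ and $\rho<1$, the space $\fL_k$ is dense in $\fL_{k_0}$ for the norm $\|\cdot\|_\rho$.
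\end{lem}

\begin{proof}
Let $\xi^\alpha_i$ be the functional $Y\mapsto\partial^\alpha Y_i(0)$. We call these functionals monomials. Let $\mathcal{D}$ be the Banach space of sums $\sum c_{\alpha,i}\xi^\alpha_i$ with $c_{\alpha,i}\to0$. Its norm $\max|c_{\alpha,i}|_\K$ is dual to $\|\cdot\|_1$. The operator $D_j\psi=\psi\circ\operatorname{ad}(\partial_j+R_j)$ preserves finite sums and has norm at most one, so it acts on $\mathcal{D}$. It differs from the shift $\xi^\alpha_i\mapsto\xi^{\alpha+e_j}_i$ by an operator of norm less than one.

Let $I_k\subseteq\mathcal{D}$ be the annihilator of $\fL_k$. These spaces are closed and increase with $k$. They are $D_j$-invariant because $\fL_k$ is an ideal. Order the monomials by $|\alpha|$, then lexicographically in $\alpha$, then by $i$. The \emph{leading monomial} of $\psi\ne0$ is the largest one whose coefficient has absolute value $\|\psi\|$. The set $S_k$ of leading monomials of elements of $I_k$ is invariant under both shifts. By Dickson's lemma, $S_k$ is a fixed set $S$ for all $k\ge k_0$. Moreover, $S$ is generated under the shifts by the leading monomials of finitely many $\psi_l\in I_{k_0}$. Normalize their leading coefficients to be one.

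For $e\in S$ choose $\phi_e\in I_{k_0}$ of the form $D_1^{\beta_1}D_2^{\beta_2}\psi_l$ with leading monomial $e$. For a monomial $e\notin S$ put $\phi_e=e$. Since there are finitely many $\psi_l$, there is a single $q<1$ such that, for all $e$,
\[
\phi_e=e+(\text{smaller monomials with coefficients of absolute value}\le1)+(\text{a term of norm}\le q).
\]
Thus $e\mapsto\phi_e$ is a perturbation, of norm at most $q$, of a unitriangular isometry. It is therefore an automorphism of $\mathcal{D}$. So every $\psi\in I_k$ is the sum of an element of $I_{k_0}$ and an element supported outside $S$. For $k\ge k_0$ the second summand lies in $I_k$. It must vanish, since otherwise its leading monomial would lie in $S$. Hence $I_k=I_{k_0}$.

A functional that is continuous for $\|\cdot\|_\rho$ has coefficients $O(\rho^{|\alpha|})$, so it belongs to $\mathcal{D}$. If it vanishes on $\fL_k$, it therefore vanishes on $\fL_{k_0}$. The Hahn--Banach theorem finishes the proof.
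\end{proof}

We need the lemma in the following finite form.

\begin{lem}\label{lem:finite}
For every function $k\colon\N\to\N$ there is $\bar C$ with the following property. Let $Z$ be a $\kappa$-system at $x$ with $\kappa\le1/\bar C$. Then there are an integer $1\le C\le\bar C$, a radius $r'\in[4\kappa^C,\kappa^2]$, and vector fields $Z'_1,\ldots,Z'_{32},E_1,E_2$ such that:
\begin{enumerate}
\item each of these fields is a real linear combination of the brackets of $Z_1,\ldots,Z_{32}$ of length between $k(C)$ and $\bar C$, with coefficients bounded by $\kappa^{-\bar C}$;
\item on $B(x,r')$ we have $|Z_i'|\le r'/8$ and $|E_i-e_i|\le10^{-3}$;
\item $|\Delta(Z')(x)|\ge2\kappa^C$.
\end{enumerate}
\end{lem}

\begin{proof}
Otherwise take a sequence of counterexamples with $\bar C=n$, and let $N=\ln(1/\kappa)$. The Taylor series of the $Z_i$ at $x$ are convergent power series over $\K$. Let $\fL$ be the Lie algebra they generate. Each element of $\fL$ is represented by fields that are moderate on $B(x,\kappa/2)$. By Cauchy's estimates, for $C'\ge2$ its Gauss norm on the polydisc of radius $|\kappa^{C'}|_\K$ is the absolute value of its supremum norm on $B(x,\kappa^{C'})$.

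By hypothesis, $\fL^{(4)}$ contains two fields that are independent at the origin. In characteristic zero, a solvable Lie algebra of formal vector fields in two variables has derived length at most four \cite{MP}. So $\fL$ is not solvable. Also, $\fL$ contains fields with the values $e_1,e_2$ at the origin. After rescaling the variable by a large power of $\kappa$, the algebra $\fL$ satisfies the hypothesis of Lemma \ref{lem:noether}. Let $k_0$ be given by that lemma.

The ideal $\mathfrak{J}=(\fL_{k_0})^{(4)}$ is not abelian, because $\fL/\mathfrak{J}$ is solvable. By \eqref{eq:wedge}, the span of the functions $Y\wedge Y'$ with $Y,Y'\in\mathfrak{J}$ is nonzero. This span is invariant under differentiation along $\fL$, which is transitive at the origin. So one of these functions is nonzero at the origin. Hence there are $Z_i',E_i\in\fL_{k_0}$ with $\Delta(Z')(0)\ne0$ and $E_i(0)=e_i$.

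Choose $r'=\kappa^{C'}$, with $C'$ so large that Lemma \ref{lem:noether} gives density at this radius and that $E_i-e_i$ has Gauss norm less than one there. Multiply the $Z'_i$ by a power of $\kappa$ so that their Gauss norms are less than $|r'|_\K$. Then choose $C>C'$ with $|\Delta(Z')(0)|_\K>|\kappa^C|_\K$. These conditions are open. So by density we may take all 34 fields in $\fL_{k(C)}$, keeping the same $C$. They are then finite combinations of brackets of length at least $k(C)$, with moderate coefficients. Thus (1)--(3) hold along the ultrafilter with a fixed $\bar C$, which is a contradiction.
\end{proof}

\subsection{Realizing brackets in the group}
The coefficients in Lemma \ref{lem:finite} may be huge. A naive product of powers of commutators would leave the ball on which we control the maps. We avoid this by following the desired flow inside a nilpotent lattice.

\begin{lem}\label{lem:step}
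For every function $\ell\colon\N\to\N$ there is $\bar C$, and then for every $p>0$ there is $\kappa_0$, such that the following holds. If $x$ has property $\mathcal{P}(\kappa,\delta)$ with $\kappa\le\kappa_0$ and $\delta\le\kappa^p$, then there is an integer $1\le C\le\bar C$ such that whenever
\[
\delta^{\ell(C)}\le\delta'\le\kappa^{C/\theta},
\]
the point $x$ has property $\mathcal{P}(\kappa^C,\delta')$ and has a frame of size $\delta'$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:finite} to the function $5\ell$, and write $k=5\ell(C)$. Let $W$ be one of the resulting 34 fields. We claim that some $g\in\Gamma^+$ satisfies
\begin{equation}\label{eq:realize}
g=\exp(\delta'W)+O(\delta^k)\quad\text{on }B(x,r'/2).
\end{equation}
Here and below, implied constants depend only on $\ell$ and $p$.

Put $X_i=\delta Z_i$ and $L=\lceil\delta^{-\bar C(1+1/p)}\rceil$. Then $\delta'W=L\,w(X)$, where $w$ is a Lie polynomial whose monomials have length between $k$ and $\bar C$ and whose coefficients are at most one. Fix an integer $s\ge\bar C(2+1/p)$, so that $L\delta^s=O(\delta^k)$. Let $\mathfrak{n}$ be the free $s$-step nilpotent real Lie algebra on 32 generators. Make it a group by the Baker--Campbell--Hausdorff product $*$, and set $\Psi(u)=\exp u(X)$. For $u,u'$ in a compact set, and with the matching sign convention for brackets,
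\begin{equation}\label{eq:BCH}
\Psi(u)\Psi(u')=\Psi(u*u')+O(\delta^s)\quad\text{on }B(x,r/4).
\end{equation}
Indeed, $\Psi(u)\Psi(u')$ and $\Psi(u*u')$ are bounded holomorphic functions of $\delta$ on a fixed disc, and they agree to order $s$.

Let $\Lambda$ be the $k$th term of the lower central series of the subgroup of $(\mathfrak{n},*)$ generated by the 32 generators. It is a cocompact lattice in $\mathfrak{n}_k$ \cite[Ch.~II]{Ra}. So we can write $jw=u_j*\lambda_j$ with $\lambda_j\in\Lambda$, with $u_j$ in a fixed compact subset of $\mathfrak{n}_k$, and with $u_0=0$. The elements
\[
\lambda_{j+1}*\lambda_j^{-1}=u_{j+1}^{-1}*w*u_j
\]
lie in a fixed finite subset of $\Lambda$. Write each of them as a word in the generators, and let $\gamma_j\in\Gamma^+$ be the same word in the $g_i$. By \eqref{eq:BCH},
\[
\Psi(u_{j+1})\,\gamma_j\,\Psi(u_j)^{-1}=\exp(\delta'W/L)+O(\delta^s).
\]
On $B(x,3r'/4)$ the field $\delta'W$ has size $o(r')$ and Lipschitz constant $o(1)$. Compose the last relation for $0\le j<L$ and use Gronwall's inequality. This gives
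\[
\Psi(u_L)\,\gamma_{L-1}\cdots\gamma_0=\exp(\delta'W)+O(L\delta^s)\quad\text{on }B(x,r'/2).
\]
Since $u_L$ is a bounded element of $\mathfrak{n}_k$, we have $\Psi(u_L)=\id+O(\delta^k)$. This proves \eqref{eq:realize}.

Now $\delta^k\le\delta'^5$ and $\delta'^\theta\le\kappa^C\le r'/4$. So $W=E_1,E_2$ gives a frame of size $\delta'$. For $W=Z_i'$, put $Z_i''=(\log g)/\delta'$. By \ref{A4}, $Z_i''=Z_i'+O(\delta'r')$ on $B(x,r'/4)$. Hence $\Delta(Z'')(x)=\Delta(Z')(x)+O(\delta')$. Thus $Z''$ is a $\kappa^C$-system of radius $r'/4$, and \ref{A4} gives $\mathcal{P}(\kappa^C,\delta')$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:persist}]
Let $\bar C$ be the constant of Lemma \ref{lem:step} for $\ell(C)=2C$, and let $p_*=\bar C/\theta$. Suppose first that $\delta\le\kappa^{p_*}$. Then $\delta\le\kappa^{C/\theta}$, so the lemma gives frames of all sizes in $[\delta^{2C},\delta]$. It also gives $\mathcal{P}(\kappa^C,\delta^{2C})$. Since $\kappa^C\le\kappa$ and $\delta^{2C}\le(\kappa^C)^{p_*}$, we can repeat this indefinitely. So $x$ is homogeneous.

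For general $p$, apply Lemma \ref{lem:step} once with $\ell(C)=\lceil Cp_*/p\rceil$ and $\delta'=\delta^{\ell(C)}$. Then $\delta'\le(\kappa^C)^{p_*}$, and we are in the first case.
\end{proof}

\section{Existence of a homogeneous point}\label{sec:exist}

In this section we prove Proposition \ref{prop:exist}. Throughout, we assume that $E\subseteq B_\R(0,1)$ has positive area and contains no homogeneous point.

\subsection{Collapse of commutators}
Let $F_d$ be the free group on $d$ letters.

\begin{lem}\label{lem:collapse}
For every word $u\in F_d^{(3)}$ there is $c>0$ such that for all small $\eps$ and all $g_1,\ldots,g_d\in\Gamma^+$ with $\|g_i\|_8\le\eps$,
\[
\|u(g_1,\ldots,g_d)\|_1\le\exp(-\eps^{-c}).
\]
\end{lem}

The proof uses a simple way of moving away from zeros.

\begin{lem}\label{lem:ball}
Let $\phi_1,\ldots,\phi_q$ be holomorphic functions on $B_2$ that are moderate and not negligible. Then there is a complex point $z\in B_1$ such that no $\phi_i(z)$ is negligible and $\phi_i=(1+o(1))\phi_i(z)$ on $B(z,N^{-3})$.
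\end{lem}

\begin{proof}
By \ref{A2}, each $|\phi_i|$ exceeds some $e^{-CN}$ outside a subset of $B_\R(0,1/2)$ of small area. So the product $\phi$ of the $\phi_i$ is not negligible on $B_{1/2}$. Let $z$ maximize $|\phi(z)|(1-|z|)^N$ on $B_1$. Then $|\phi(z)|\ge e^{-CN}$, and $1-|z|$ is bounded below. Also $|\phi|\le C|\phi(z)|$ on $B(z,1/N)$, so $\phi$ has no zeros on some ball $B(z,c/N)$. There each $\ln|\phi_i|$ is harmonic and at most $CN$, and its value at $z$ is at least $-CN$. By Harnack's inequality its gradient is $O(N^2)$ on the ball of half the radius.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:collapse}]
Define finite sets of words by $W_0=\{[g_i,g_j]\}$ and
\[
W_{j+1}=\{[w,sws^{-1}]: w\in W_j,\ s\in\{g_1,\ldots,g_d\}\}.
\]
Then $W_2\subset F_d^{(3)}$. Let $e^{-N}$ be the largest size on $B_1$ of a word in $W_2\cup\{u\}$, and let $u_*$ be a word attaining it. If the lemma fails, there is a sequence with $\eps\to0$ and $N\le\eps^{-o(1)}$. Then $N\to\infty$, the $g_i$ are tame, and $u_*\not\equiv\id$. Let $G$ be the group of words in the sequences $g_i$, taken modulo negligible errors. We have $u_*\in G^{(3)}$, and we will derive a contradiction.

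\noindent\textbf{Step 1.} (A solvable Lie algebra.) By \ref{A2}, the words in $W_2\cup\{u\}$ have size at most $e^{-cN}$ on $B_7$. Let $\mathcal{X}$ be the set of fields $s_*\log w$ on $B_3$, where $s\in G$ and $w\in W_2\cup\{u\}$. Let $\fL$ be the closure of their $\K$-span, for the absolute values of the supremum norms on smaller balls. The space $\fL$ is nonzero and $G$-invariant. It is also a Lie algebra. Indeed, for $X\in\mathcal{X}$ the map $\exp X$ belongs to $G$. The logarithmic series that expresses $\operatorname{ad}X$ in powers of $(\exp X)_*-1$ converges, because $X=O(e^{-cN})$.

Suppose that $\Delta$ does not vanish on $\fL^{32}$. By multilinearity it does not vanish on some tuple from $\mathcal{X}$. By \ref{A2}, its value on this tuple is at least $e^{-KN}$ at some point $x\in E$, for some $K$. Then $x$ has property $\mathcal{P}(e^{-KN},e^{-cN/2})$, with $r=1$. By Proposition \ref{prop:persist} the point $x$ is homogeneous, contrary to our assumption.

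So $\Delta$ vanishes, and $\fL^{(4)}$ is abelian by \eqref{eq:wedge}. Thus $\fL$ is solvable. By the Baker--Campbell--Hausdorff formula, the normal closure of $W_2$ in $G$ is solvable too. So $W_j$ is trivial in $G$ for large $j$. This has the following consequence for any quotient $\bar G$ of $G$:
\begin{equation}\label{eq:dich}
\parbox{0.8\textwidth}{either $\bar G$ is abelian, or some nontrivial $\bar w\in\bar G$ commutes with its conjugates by all the generators.}
\end{equation}
Let $\mathfrak{a}$ be the last nonzero derived algebra of $\fL$. It is abelian and $G$-invariant. By \eqref{eq:wedge}, $Y\wedge Y'$ is a constant in $\K$ for all $Y,Y'\in\mathfrak{a}$.

\noindent\textbf{Step 2.} Suppose that $Y\wedge Y'\not\equiv0$ for some $Y,Y'\in\mathfrak{a}$. A divergence free field that commutes with $Y$ and $Y'$ has constant determinant with each of them, so it lies in their span. Hence $\mathfrak{a}$ is two-dimensional, and we get a homomorphism $\rho\colon G\to\SL(2,\K)$. If $\rho(g)=\pm1$, then Lemma \ref{lem:interp}(2), applied to $2\log g$, shows that $\log g\in\mathfrak{a}$. Therefore $\ker\rho$ is abelian and $-1\notin\rho(G)$.

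Apply \eqref{eq:dich} to $\rho(G)$. In the second alternative, $\rho(G)$ normalizes the centralizer of a non-central element of $\SL(2,\K)$. Over an algebraic closure, it then lies in a Borel subgroup or in the normalizer of a torus. In either alternative $\rho(G)$ is metabelian. So $G^{(3)}$ is trivial, a contradiction.

\noindent\textbf{Step 3.} Otherwise, fix a nonzero $Y\in\mathfrak{a}$. Then $Y\wedge g_*Y\equiv0$ for all $g\in G$. Apply Lemma \ref{lem:ball} to the non-negligible components of $Y$ and of $u_*-\id$, and rescale the resulting ball to a fixed size. The elements of $G$ remain tame, $u_*\not\equiv\id$ still holds, and $Y$ is nearly constant. Choose holomorphic coordinates $(t,y)$ with bounded distortion and area form $dt\wedge dy$, such that $t$ is a multiple of the Hamiltonian of $Y$. Every $g\in G$ then has the form
\begin{equation}\label{eq:triangular}
g(t,y)\equiv\big(\bar g(t),\ y/\bar g'(t)+b_g(t)\big).
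\end{equation}
The elements with $\bar g\equiv\id$ commute with each other.

Apply \eqref{eq:dich} to the group of the maps $\bar g$. If this group is abelian, then $u_*\equiv\id$, a contradiction. If not, let $X=\log\bar w$. This is a non-negligible vector field in the variable $t$. By Lemma \ref{lem:interp}(3), $[X,\bar s_*X]\equiv0$ for each generator $s$. Apply Lemma \ref{lem:ball} once more, to $X$ and to a non-negligible component of $u_*-\id$, and rescale. On the new ball we can change the variable $t$, with bounded distortion, so that $X$ is constant. Then $\bar s_*X$ is constant as well, so each $\bar s$ is affine up to a negligible error. The affine group of the line is metabelian. So $u_*\equiv\id$ on the new ball, which is again a contradiction.
\end{proof}

\subsection{From the chart to the surface}\label{ss:global}
We now finish the proof of Proposition \ref{prop:exist}. Embed $M$ analytically in a Euclidean space. This lets us measure the size of a map on a complex neighborhood of $M$.

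\noindent\textbf{Step 1.} (Global smallness.) Fix non-commuting words $u_1,u_2\in F_2^{(3)}$. Starting from a very small free pair, iterate the substitution $(a,b)\mapsto(u_1(a,b),u_2(a,b))$. All the pairs are free. By \ref{A1} they stay small on a fixed ball larger than $B_8$. By Lemma \ref{lem:collapse} and \ref{A2}, their sizes on $B_8$ satisfy
\begin{equation}\label{eq:tower}
\eps_{k+1}\le\exp(-\eps_k^{-c}).
\end{equation}
Their word lengths in the initial pair satisfy $L_k\le C^k$.

A word of length $L$ extends to a bounded holomorphic map on the $e^{-CL}$-neighborhood of $M$. Apply the three balls inequality along chains of $O(e^{CL})$ balls. On the neighborhood of half that width, the $k$th pair has size at most $C\eps_k^{\exp(-e^{C'L_k})}$. By \eqref{eq:tower}, for large $k$ this is much smaller than the width.

From such a pair we run the iteration \eqref{eq:ghys}, which converges to the identity by \ref{A1}. Let $(f,g)$ be a late term of this iteration, and let $F=\langle f,g\rangle$. The maps $f$ and $g$ are commutators of area preserving maps that are $C^1$ close to the identity, so $F$ consists of Hamiltonian diffeomorphisms. The subsequent terms give nontrivial elements $c_n\in[F,F]$. They tend to the identity on a fixed complex neighborhood of $M$ and on a fixed ball larger than $B_8$.

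\noindent\textbf{Step 2.} (An approximate first integral.) Put $c^{(0)}=c_n$. Let $c^{(j+1)}$ be the larger on $B_1$ of the two commutators $[c^{(j)},sc^{(j)}s^{-1}]$, $s=f,g$. These elements are nontrivial. Let $e^{-N_j}$ be their sizes on $B_1$. The element $c^{(3)}$ is a third derived word in eight conjugates of $c_n$. So $N_3\ge e^{cN_0}$, by Lemma \ref{lem:collapse} and \ref{A2}. Hence $\ln N_{j+1}/\ln N_j\to\infty$ for some $j\le2$. Put $a=c^{(j)}$ and $N=N_j$, and use the coarse gauge from now on. By \ref{A2}, on a fixed complex neighborhood of $M$,
\[
[a,sas^{-1}]\equiv\id,\qquad s=f,g.
\]

Take logarithms of $a$ in the charts of a finite atlas. By Lemma \ref{lem:interp}(1) they agree up to negligible errors. A partition of unity joins them into a smooth vector field $Y$ on $M$. Let $\sigma=\sup_M|Y|$. By \ref{A2}, $e^{-CN}\le\sigma\le e^{-cN}$. The divergence of $Y$ is negligible. So is its flux, because $a$ is a commutator of maps close to the identity. By the Hodge decomposition, there is a smooth function $H$ on $M$, with Hamiltonian field $X_H$, such that $Y\equiv\sigma X_H$ in every $C^r$ norm. It has the following properties.
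\begin{enumerate}[label=(H\arabic*),leftmargin=*]
\item\label{H1} $a\equiv\exp(\sigma X_H)$ in every $C^r$ norm, and $\sup|X_H|\equiv1$.
\item\label{H2} $\|X_H\|_{C^r}\le N^{C_r}$ for every $r$. This follows from \ref{A3} and Cauchy's estimates.
\item\label{H3} $|X_H|\ge e^{-N^2}$ outside a set of area $o(1)$. This follows from \ref{A2}.
\item\label{H4} $\{H,H\circ s\}\equiv0$ for $s=f,g$. Indeed, this Poisson bracket has mean zero, and its gradient is negligible by Lemma \ref{lem:interp}(3).
\end{enumerate}

Lift the area to $\mathbb{P}TM$ along the line field $\ker dH$, and let $\hat m$ be the weak limit of these measures. It projects to the area. By \ref{H3} and \ref{H4}, it is $F$-invariant.

\noindent\textbf{Step 3.} (Closed orbits of $X_H$.) Near a point where $|X_H|$ is maximal, there is a transversal arc on which $|X_H|\ge1/2$ and $H$ changes monotonically by at least $N^{-C}$. Almost every orbit through this arc is closed, and the integral of the period with respect to $H$ is at most $\vol(M)=1$. So one of these orbits has period $T_0\le N^C$. Its period and its diameter are at least $N^{-C}$. By \ref{H2}, along any closed orbit of period at most $2T_0$, the function $|X_H|$ varies by a factor of at most $\exp(N^{C})$.

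For large $K$, continue this orbit to a maximal cylinder $\mathcal{A}_K$ of closed orbits on which $|X_H|>\exp(-N^K)$ and the period $T$ lies in $(T_0/2,2T_0)$. View $T$ as a function of $H$ on this cylinder. Steps 4 and 5 treat the two possibilities for $dT/dH$.

\noindent\textbf{Step 4.} (No twist.) Suppose that $dT/dH$ is uniformly negligible on $\mathcal{A}_K$ for every $K$. Then $T\equiv T_0$. So each of the two boundary orbits of $\mathcal{A}_K$ contains a point where $|X_H|=\exp(-N^K)$. For large $K$ these orbits have length at most $\exp(-N^{K-1})$, so they bound tiny discs. Neither disc can contain $\mathcal{A}_K$. Hence $M$ is a sphere, made of $\mathcal{A}_K$ and the two discs.

Let $I=T_0(H-\min H)$. Since $K$ is arbitrary, $\vol\{I<\alpha\}\equiv\alpha$ for $0\le\alpha\le1$. For $\alpha\in[1/5,4/5]$, the level set $\gamma_\alpha=\{I=\alpha\}$ is a single closed orbit. Its length is bounded below, so $1/|X_H|$ is moderate on it.

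Let $s=f$ or $g$. By \ref{H4}, $I\circ s\equiv\beta$ on $\gamma_\alpha$ for some number $\beta$. Up to a set of negligible area, the complement of $s\gamma_\alpha$ then consists of two connected sets, of areas $\beta$ and $1-\beta$. But $s\gamma_\alpha$ divides the area as $\gamma_\alpha$ does. So $\beta\equiv\alpha$ or $\beta\equiv1-\alpha$. By continuity and area preservation, $s$ either preserves or exchanges the two bands $\{1/5\le I\le2/5\}$ and $\{3/5\le I\le4/5\}$, up to negligible errors. Therefore $I\circ s^2\equiv I$ on the first band.

The $C^2$ norm of $I\circ s^2-I$ is moderate, so its differential is negligible too, on a neighborhood of $\{1/4\le I\le1/3\}$. Hence, up to negligible errors, $s^2$ commutes with the flow of $I$ there and acts on each $\gamma_\alpha$ as a rotation. Thus the fixed analytic map $[f^2,g^2]$ has displacement tending to zero on sets whose areas tend to $1/12$. It must be the identity. This is impossible, since $F$ is free.

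\noindent\textbf{Step 5.} (Twist.) So $dT/dH$ is non-negligible on some orbit in some $\mathcal{A}_K$. Take action-angle coordinates $(\varphi,I)$ in which this orbit is $\{I=0\}$. By \ref{H2} they exist on an annulus of non-negligible width, and they and their inverse have moderate derivatives of each order. By \ref{H1},
\[
a(\varphi,I)\equiv(\varphi+\sigma\nu(I),\,I),
\]
where $\nu'(0)$ is not negligible. Put $I=\rho v$, with $\rho=\exp(-N^{K'})$ and $K'$ large. Let $L=\lfloor1/(\sigma\rho|\nu'(0)|)\rfloor$, which is moderate. Iterates of a shear grow polynomially, so the errors remain negligible after $L$ steps. Thus, in any prescribed $C^r$ norm on $\T\times[-1,1]$,
\[
a^L(\varphi,v)=(\varphi+\text{const}\pm v,\,v)+o(1).
\]
This map is exact and area preserving. Fix one large $n$ and put $b=a^L\in F$. By the KAM theorem of Lazutkin and P\"oschel \cite{La,Po}, there are $C^1$ coordinates $(\varphi,\alpha)$ on an annulus, and a compact set $\mathcal{C}\subset\R$ of positive measure, such that
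\[
b(\varphi,\alpha)=(\varphi+\alpha,\alpha)\quad\text{on }\mathcal{K}=\T\times\mathcal{C}.
\]
We may assume that $\mathcal{C}$ has positive measure near each of its points. Write $C_\alpha=\T\times\{\alpha\}$.

On $\mathcal{K}$ the derivative of $b$ is a constant nontrivial unipotent. By Poincar\'e recurrence, over $\mathcal{K}$ the measure $\hat m$ is carried by $\ker d\alpha$. Since $\hat m$ is $F$-invariant, for every $w\in F$,
\begin{equation}\label{eq:tangent}
d\alpha\wedge d(\alpha\circ w^{-1})=0\quad\text{almost everywhere on }\mathcal{K}\cap w\mathcal{K}.
\end{equation}
It follows that, for $\alpha_0\in\mathcal{C}$, the curve $wC_{\alpha_0}$ cannot cross from one side of $C_{\alpha_0}$ to the other. If it did, $wC_{\alpha'}$ would meet $C_\alpha$ for all $\alpha,\alpha'$ near $\alpha_0$. The map $(\alpha,\alpha\circ w^{-1})$ would then send $\mathcal{K}\cap w\mathcal{K}$ onto a set of positive measure. By the area formula, this contradicts \eqref{eq:tangent}.

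Suppose that the circles $C_\alpha$ are essential. Since $w$ is Hamiltonian, the signed area between the lifts of $C_\alpha$ and $wC_\alpha$ to the annular cover is zero. As these curves do not cross, they coincide. Suppose instead that the circles are contractible. After shrinking $\mathcal{C}$, they bound discs with areas in some interval $[\tau,1/2]$, where $\tau>0$. The images of one such disc under $F$ have equal areas, and their boundaries do not cross. So these images are equal or have disjoint interiors, and there are at most $1/\tau$ of them.

In both cases there is $q\ge1$ such that $f^q$ and $g^q$ preserve each $C_\alpha$, $\alpha\in\mathcal{C}$, together with its orientation. On almost every such circle they preserve the conditional measure of the area, which has a positive continuous density. So they act on it as rotations, and they commute there. Then $[f^q,g^q]$ is the identity on a set of positive area, hence everywhere. This contradicts the freeness of $F$ and proves Proposition \ref{prop:exist}.\qed

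\section{Regularity of invariant structures}\label{sec:reg}

By a \emph{structure} we mean a section of a bundle associated with the frame bundle of $M$. We will use functions, line fields, quadratic forms up to sign, and nonzero vectors up to sign.

Let $x$ be a homogeneous point, let $r_j=2^{-j}$, and let $V=B_\R(x,r_{j_0})$ with $j_0$ large.

\begin{lem}\label{lem:steer}
For each $y\in V$ there are elements $G_j^y\in\Gamma^+$, $j\ge j_0$, such that:
\begin{enumerate}
\item $|G_j^y(y)-x|\le r_j$;
\item $G^y_j$ is holomorphic on $B(y,r_j^\theta/100)$, and is within $1/100$ of the identity in $C^6$ there;
\item $D_yG_j^y$ converges to a matrix $L(y)$ with $\|L(y)-I\|\le C|y-x|^{1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with $G_{j_0}^y=\id$. If $G_j^y(y)$ is already within $r_{j+1}$ of $x$, put $G^y_{j+1}=G^y_j$. Otherwise take a frame $g_1,g_2$ of size $r_j/10$. There are integers $|m_i|\le10$ such that $g_1^{m_1}g_2^{m_2}$ moves $G_j^y(y)$ to within $r_{j+1}$ of $x$. Put $G_{j+1}^y=g_1^{m_1}g_2^{m_2}G_j^y$. By Cauchy's estimates, the new factor is within $Cr_j^{1-6\theta}$ of the identity in $C^6$ on $B(x,r_j^\theta/2)$. These bounds are summable, and the first nontrivial factor occurs when $r_j\le2|y-x|$.
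\end{proof}

\begin{prop}\label{prop:reg}
Let $s$ be a measurable $\Gamma$-invariant structure, defined almost everywhere on an invariant set $A$ with $\vol(A\cap V)>0$. Then $A$ contains almost all of the open set $U=\Gamma V$, and $s$ agrees almost everywhere with a $C^4$ invariant structure on $U$. If $s$ is a function, it is constant on $U$.
\end{prop}

\begin{proof}
\noindent\textbf{Step 1.} (Continuity.) Take a density point $y_0\in V$ of $A$ at which $s$ is approximately continuous. The map $G_j^{y_0}$ sends $B_\R(y_0,4r_j)$ over $B_\R(x,r_j)$, and its derivative on that ball tends uniformly to $L(y_0)$. So $x$ is a density point of $A$, and $s$ has an approximate limit at $x$. For any $y\in V$, the map $G_j^y$ sends $B_\R(y,r_j)$ into $B_\R(x,4r_j)$. So the same holds at $y$, and therefore at every point of $U$. Replace $s$ by its approximate limit. It is then exactly invariant on $U$, and $s(y)=L(y)^{-1}s(x)$ for $y\in V$. This proves the statement about functions. It also gives, in fiber coordinates near $s(x)$,
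\begin{equation}\label{eq:holder}
|s(y)-s(x)|\le C|y-x|^{1/2}.
\end{equation}

\noindent\textbf{Step 2.} (A Taylor expansion at $x$.) For small $r$, put $\delta=r^{20}$ and $R=\delta^\theta=r^{1/50}$. Take a frame $g_1,g_2$ of size $\delta$, and let $Y_i=(g_i-\id)/\delta$. These fields are holomorphic and within $1/100$ of $e_i$ on $B(x,R)$. Put $\Phi_t=\exp(t_1Y_1)\exp(t_2Y_2)$. The map $t\mapsto\Phi_t(x)$ is a holomorphic chart whose image contains some ball $B(x,cR)$. Define a structure $\tilde s$ by $\tilde s(\Phi_t(x))=D_x\Phi_t\,s(x)$. Its derivatives of order five are $O(R^{-5})$.

Let $y=\Phi_t(x)\in B_\R(x,r)$, and let $g=g_1^{m_1}g_2^{m_2}$ with $m_i=\lfloor t_i/\delta\rfloor$. The error estimate for Euler's method gives $g=\Phi_t+O(\delta)$ on $B(x,R/2)$. So $g^{-1}y=x+O(\delta)$, and the derivative of $g$ at $g^{-1}y$ is $D_x\Phi_t+O(\delta/R)$. By invariance and \eqref{eq:holder}, $|s(y)-\tilde s(y)|\le C\delta^{1/2}$. Thus on $B_\R(x,r)$ the structure $s$ is within $C(r/R)^5=Cr^{4.9}$ of a polynomial of degree four. Comparing these polynomials at dyadic radii, we obtain a single polynomial $Q$ with $|s(y)-Q(y)|\le C|y-x|^{4.9}$.

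\noindent\textbf{Step 3.} For $y\in V$, the structure $s$ is within $Cr_j^{4.9}$ of $(G_j^y)^*Q$ on $B_\R(y,r_j)$. By Lemma \ref{lem:steer}(2), these pullbacks are uniformly bounded in $C^5$. So on every small ball of radius $r$ centered in $V$, the structure $s$ is within $Cr^{4.9}$ of a polynomial of degree four. By Campanato's criterion \cite{Ca}, $s$ is $C^4$ on $V$, and hence on $U$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:final}

We first prove Theorem \ref{thm:rigidity}. A probability measure on the projective line has zero, one, or two atoms of mass at least $1/2$. In the first case its conformal barycenter \cite{DE} determines a positive definite quadratic form of determinant one. In the second case it determines a line. In the third case the two atoms are the null lines of a form of determinant $-1$, defined up to sign.

After shrinking $A$, we therefore have a measurable invariant structure $s$ of one of these three types. Take the chart and the pairs $(a_k,b_k)$ of Proposition \ref{prop:pair}. By Proposition \ref{prop:exist}, some density point $x\in B_\R(0,1)$ of $A$ is homogeneous. By Proposition \ref{prop:reg}, $s$ is $C^4$ on the invariant open set $U=\Gamma V$.

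\subsection{There is no invariant line field}\label{ss:line}
Suppose that $s$ is a line field. It defines a foliation of $U$. Use charts $(t,y)$ in which the leaves are $\{t=\text{const}\}$ and the area form is $dt\wedge dy$. Changes of chart and elements of $\Gamma^+$ have the form
\begin{equation}\label{eq:tri2}
g(t,y)=\big(\bar g(t),\ y/\bar g'(t)+b_g(t)\big).
\end{equation}
In particular, the leaves carry invariant affine structures. It suffices to find a chart, centered in $V$, in which $\bar a_k$ and $\bar b_k$ are affine for some large $k$. Then a nontrivial third derived word in $a_k,b_k$ is the identity on an open set, and hence on $M$. This contradicts freeness.

\noindent\textbf{Case 1: no element of $\Gamma$ has a hyperbolic fixed point in $U$.} We claim that $\|D_zg|_s\|\le100$ whenever $g\in\Gamma$ and $z,gz\in V$. If not, consider
\[
h_j=G_j^{gz}\,g\,(G_j^z)^{-1}.
\]
These maps are bounded in $C^2$ on $B_\R(x,r_j^\theta/200)$, and they move $x$ by $O(r_j)$. Their derivatives at $x$ converge to $L(gz)\,D_zg\,L(z)^{-1}$. This matrix has determinant $\pm1$. It preserves the line $s(x)$ and expands it by more than $2$. So for large $j$, the map $h_j$ has a hyperbolic fixed point near $x$. This proves the claim.

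Consequently $|v|'=\sup\{|D_zg\,v|: g\in\Gamma,\ gz\in V\}$ is a finite, measurable, invariant norm on the line field over $U$. By Proposition \ref{prop:reg}, its unit vectors $\pm Z$ are $C^4$, and $|\operatorname{div}Z|$ is constant.

Suppose that this constant is nonzero. Choose the sign so that $\operatorname{div}Z>0$. Then $Z$ is an invariant vector field on $U$. It is complete, because $\Gamma$ moves every point of $U$ into a fixed compact neighborhood of $x$. Its flow preserves $U$ and expands area uniformly, which is impossible as $\vol(U)<\infty$.

So $\operatorname{div}Z=0$, and near $x$ we can take a chart with $Z=\partial_y$. In this chart $\bar a_k$ and $\bar b_k$ are translations.

\noindent\textbf{Case 2: some $h\in\Gamma$ has a hyperbolic fixed point $p\in U$.} After conjugating, and replacing $h$ by $h^{\pm2}$, we may assume that $p\in V$, that the eigenvalues are positive, and that $s(p)$ is the unstable direction. Let $T$ be a short arc of the stable manifold around $p$. Choose the chart so that $T=\{y=0\}$ and $t$ linearizes $h|_T$. Then $h(t,y)=(\mu t,y/\mu)$ with $0<\mu<1$. Let $\mathcal{R}\subseteq T\times T$ be the set of pairs that lie on the same leaf.

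\emph{The relation $\mathcal{R}$ is not the diagonal.} Let $S$ be the union of the leaves through $T$. Then $hS$ is the union of the leaves through $\mu T$. If $\mathcal{R}$ were the diagonal, $S\setminus hS$ would contain a nonempty open set. This is impossible, since $hS\subseteq S$ and $h$ preserves area.

\emph{There are small transverse translations.} Conjugate a frame of size $\delta=r_j$ by $G_j^p$. One of the two resulting maps, call it $g$, moves $p$ by about $\delta$ in a direction uniformly transverse to the foliation. By Cauchy's estimates, $Dg=I+O(\delta^{1-\theta})$ on a ball $B_\R(p,c\delta^\theta)$. Choose $n$ with $\mu^n$ comparable to $\delta^{1/2}$, and put $k_j=h^{-n}gh^n$. Then, uniformly on $T$,
\begin{equation}\label{eq:transl}
\bar k_j(t)=\mu^{-n}\bar g(\mu^nt)=t+\tau_j(1+o(1)),\qquad \bar k_j'\to1,\qquad b_{k_j}\to0,
\end{equation}
where $|\tau_j|$ is comparable to $\delta^{1/2}$.

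\emph{Holonomies are translations.} Let $\phi$ be the holonomy along a leaf segment joining two points of $T$. Continue the chart $(t,y)$ along this segment. Since $k_j$ is affine on leaves, formula \eqref{eq:tri2} remains valid along the segment. By \eqref{eq:transl}, $k_j$ tends to the identity near the whole segment. Hence $\phi\circ\bar k_j=\bar k_j\circ\phi$ for large $j$. Dividing by $\tau_j$ and letting $j\to\infty$ gives $\phi'=1$.

Now let $g$ be $a_k$ or $b_k$ with $k$ large. It conjugates holonomies to holonomies. So $\bar g'(t)=\bar g'(t')$ for all $(t,t')$ in the closure of $\mathcal{R}$ with $t,t'\in\frac12T$. Fix $(t_1,t_1+\tau)\in\mathcal{R}$ with $\tau\ne0$. The relation $\mathcal{R}$ is invariant under multiplication by $\mu$ and under the maps $\bar k_j^{\pm1}$. By \eqref{eq:transl}, powers of the $\bar k_j$ approximate every translation within $T$. So the closure of $\mathcal{R}$ contains $(t,t+\mu^n\tau)$ for all $t\in\frac12T$ and all large $n$. Thus the continuous function $\bar g'$ has arbitrarily small periods, and $\bar g$ is affine. This excludes the line field.

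\subsection{An invariant quadratic form is round}
So $s$ is a Riemannian metric, or a Lorentz metric up to sign, on $U$. Its area element is $\vol$. Let $U_0$ be the component of $U$ containing $x$. By Proposition \ref{prop:reg}, the absolute value of the curvature is constant. So $U_0$ is locally isometric to a space of constant curvature. The automorphisms of $(U_0,s)$ form a Lie group $\mathcal{G}$ of dimension at most three, whose topology is that of convergence of $1$-jets at $x$ \cite[Ch.~I--II]{Ko}. For large $k$, the elements $a_k$ and $b_k$ lie in the identity component $\mathcal{G}^0$. So $\mathcal{G}^0$ is not solvable, and its Lie algebra is $\mathfrak{sl}(2,\R)$ or $\mathfrak{so}(3)$.

At almost every point, the isotropy subalgebra has dimension one or two. Assigning to each point its isotropy subalgebra pushes the area forward to a finite $\operatorname{Ad}$-invariant measure on a Grassmannian of the Lie algebra. For $\mathfrak{sl}(2,\R)$ no such measure exists, by Furstenberg's lemma \cite[\S3.2]{Z}. So $\mathcal{G}^0$ is compact. Since $\mathfrak{so}(3)$ has no two-dimensional subalgebra, $\mathcal{G}^0$ has an orbit that is both open and compact. This orbit is all of $M$. Hence $M$ is a sphere, $s$ is a round metric, and $\mathcal{G}^0=\SO(3)$ acts by $C^3$ diffeomorphisms.

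It remains to show that $s$ is analytic. In $\SO(3)$ write $a_k=\exp X_k$ and $b_k=\exp Y_k$, and put $\sigma_k=|X_k|$ and $\tau_k=|Y_k|$. By \eqref{eq:ghys}, up to signs and relative errors $O(\sigma_k+\tau_k)$,
\[
X_{k+1}=X_k\times Y_k,\qquad Y_{k+1}=X_k\times(X_k\times Y_k).
\]
So for large $k$ the vectors $X_k$ and $Y_k$ are nearly orthogonal, $\sigma_{k+1}\sim\sigma_k\tau_k$, and $\tau_{k+1}\sim\sigma_k^2\tau_k$. Also, the lines spanned by $Y_k$ and $Y_{k+1}$ make an angle $O(\sigma_{k-1})$. It follows that $\tau_k^C\le\tau_{k+1}\le\tau_k/2$. It also follows that, with suitable signs, $\pm Y_k/\tau_k=Y+O(\tau_k^c)$ for some unit vector $Y\in\mathfrak{so}(3)$.

The holomorphic maps $v_k=\pm(b_k-\id)/\tau_k$ are bounded by $1/\tau_k$ on $B_2$. On $B_\R(0,2)$ they are within $O(\tau_k^c)$ of the Killing field $Y$. By \ref{A3}, the series $\sum(v_{k+1}-v_k)$ converges on a complex neighborhood of $B_\R(0,1)$. So $Y$ is analytic on $B_\R(0,1)$.

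The group $\Gamma\cap\SO(3)$ contains a free subgroup, so it is dense. Hence, for each $z\in M$, the fields $g^*Y$ with $g\in\Gamma\cap\SO(3)$ and $gz\in B_\R(0,1)$ span $\mathfrak{so}(3)$. Thus all Killing fields are analytic. The dual of the metric $s$ is a constant multiple of the sum of the squares of an orthonormal basis of Killing fields, so $s$ is analytic. This proves Theorem \ref{thm:rigidity}.\qed

\subsection{Lyapunov exponents}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The two alternatives exclude each other. Suppose that the invariant set $A=\{\lambda=0\}$ has positive area. Take a stationary measure on $\mathbb{P}TM$ that projects to $\vol|_A$. Both exponents vanish on $A$. By Ledrappier's invariance principle \cite{Le}, this measure is invariant under every $f_i$; see also \cite[\S3]{BM}. Its conditional measures form an invariant projective family, and Theorem \ref{thm:rigidity} gives (2).
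\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The law $\nu_x$ of the stable direction satisfies
\[
\nu_x=\frac1m\sum_i(D_xf_i)^{-1}_*\nu_{f_ix}.
\]
Let $p(x)$ be the largest mass of an atom of $\nu_x$. Then $p(x)\le\frac1m\sum_ip(f_ix)$. Since the area is invariant, $p$ is $\Gamma$-invariant. Where $p>0$, the map $D_xf_i$ sends the finite set of atoms of mass $p(x)$ into the corresponding set at $f_ix$. By invariance of the area again, it does so bijectively almost everywhere. If $\{p>0\}$ had positive area, the uniform measures on these finite sets would form an invariant projective family. By Theorem \ref{thm:rigidity}, $p=0$ almost everywhere.

Let $E^s_n$ be the most contracted direction of $D_xf^n_\omega$. It converges almost surely to the stable direction. For a unit vector $v$,
\[
\|D_xf^n_\omega v\|\ge\|D_xf^n_\omega\|\sin\angle(v,E^s_n).
\]
Since $\nu_x$ has no atoms, $\sup_v\mathbb{P}\big(\angle(v,E_n^s)\le1/n\big)\to0$. The quantities $n^{-1}\ln\|D_xf^n_\omega v\|$ are uniformly bounded, so (a) follows.

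Almost every ergodic component of the area is therefore hyperbolic, with a stable direction that depends on $\omega$. By \cite[Thm.~3.4]{BRH}, such a measure is either finitely supported or a normalized restriction of the area to a set of positive area. Since $\Gamma$ is infinite, a point with a finite orbit is fixed by a nontrivial element. By analyticity, such points form a null set. This proves (b).
\end{proof}

\appendix
\section{A smooth counterexample}\label{app}

A smooth action can be trivial on an open set, so Theorem \ref{thm:main} clearly fails in class $C^\infty$. The following construction, in the style of Anosov and Katok \cite{AK}, shows that it fails even on the set where the action is free.

\begin{prop}
Every closed surface has area preserving $C^\infty$ diffeomorphisms $f,g$ and an invariant compact set $Q$ of positive area, such that $\langle f,g\rangle$ is free of rank two, acts freely on $Q$, and has uniformly bounded derivatives on $Q$.
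\end{prop}

\begin{proof}
Work in one chart. We construct maps $f_n,g_n$ that permute a finite family $\mathcal{D}_n$ of disjoint closed round discs by Euclidean motions, in such a way that a word fixing a disc is the identity on it. Start with one disc and the identity maps.

For each generator $s$ and each $D\in\mathcal{D}_n$, precompose $s$ with a twist supported in $D$. Let this twist be the rotation by a small angle $\beta(s,D)\in2\pi\mathbb{Q}$ on a slightly smaller concentric disc $D'$. Use the same ratio of radii for all the discs. The stabilizer of $D$ now acts on $D'$ through a finite group of rotations. In one disc from each orbit, fill almost all of an open fundamental sector of $D'$ with finitely many disjoint discs. Let $\mathcal{D}_{n+1}$ consist of all their images.

A shortest nontrivial reduced word that fixes a disc of $\mathcal{D}_n$ traces a simple cycle in the Schreier graph. Choose the angles so that their signed sum along every simple cycle is nonzero modulo $2\pi$. Then such a word fixes no disc of $\mathcal{D}_{n+1}$. So the length of the shortest word fixing a disc increases at each step.

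Let the area lost at each step be summably small. Then take the angles so small that $f_n$ and $g_n$ converge in $C^\infty$ to diffeomorphisms $f$ and $g$. The set $Q=\bigcap_n\bigcup_{D\in\mathcal{D}_n}D$ has positive area. The limits permute each $\mathcal{D}_n$ as $f_n$ and $g_n$ do, so no nontrivial word fixes a point of $Q$. On $Q$, the derivatives of $f$ and $g$ are limits of rotations, and hence are rotations.
\end{proof}

\end{document}
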